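\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defi}{Definition}
\newtheorem*{wall}{Wall's theorem}
\newtheorem*{bo}{Theorem (Berndt--Olmos)}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BH}{\mathbb H}
\newcommand{\CX}{\mathcal X}
\newcommand{\CH}{\mathcal H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\ff}{\mathfrak f}
\newcommand{\D}{\partial}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vcdim}{vcdim}
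\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Minimal spines for all lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every lattice in the isometry group of a symmetric space of non-compact type has a minimal invariant spine which is a cocompact equivariant deformation retract and whose dimension is the virtual cohomological dimension. We also prove that all of Ash's well-rounded retracts for general linear groups over division algebras are minimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a symmetric space of non-compact type and $\Gamma\subset\Isom(S)$ a lattice. The subject of this paper is how small a contractible $\Gamma$-invariant subset of $S$ can be. The basic example is the action of $\SL_m\BZ$ on the space of unimodular positive definite forms. Soul\'e \cite{Soule} and Ash \cite{Ash84} showed that the forms whose shortest integral vectors span $\BR^m$ make up a cocompact equivariant deformation retract, the {\em well-rounded retract}. Its dimension is the virtual cohomological dimension $\vcdim(\SL_m\BZ)$, which is the least possible. Pettet and Souto \cite{PS} proved that it is also as small as possible with respect to inclusion, in the following sense.

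\begin{defi}
A {\em minimal $\Gamma$-invariant spine} of $S$ is a subset which is minimal among the closed, contractible, $\Gamma$-invariant subsets of $S$.
\end{defi}

\noindent Our main result is that a retract with all of these properties exists for every lattice.

\begin{thm}\label{main}
Let $S$ be a symmetric space of non-compact type and $\Gamma\subset\Isom(S)$ any lattice. There is a closed $\Gamma$-invariant subset $\CX\subset S$ with the following properties:
\begin{enumerate}
\item $\CX$ is a $\Gamma$-equivariant deformation retract of $S$, and $\CX/\Gamma$ is compact.
\item $\CX$ has a $\Gamma$-invariant triangulation and $\dim\CX=\vcdim(\Gamma)$.
\item $\CX$ is a minimal $\Gamma'$-invariant spine for every finite index subgroup $\Gamma'\subset\Gamma$.
\item Every map $\CX\to\CX$ which is properly homotopic to the identity is surjective.
\end{enumerate}
\end{thm}

The lattice may have torsion, may be reducible, and need not lie in the identity component of $\Isom(S)$. Observe that no invariance is involved in (4).

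Already the existence of a set satisfying (1) and (2) has been an open problem; see \cite{Yasaki,Lacoste-spines}. Such sets were constructed by Ash \cite{Ash77,Ash84} for linear symmetric spaces, and by Yasaki \cite{Yasaki} for groups of $\BQ$-rank one; for real rank one see \cite[Proposition 2.6]{ADMS}. MacPherson and McConnell \cite{MM} constructed them for the torsion-free finite index subgroups of $\Sp_4\BZ$, but their retracts are not equivariant under the whole group. For $\Sp_{2g}\BZ$, Bavard \cite{Bavard} found a retract of codimension one. Lacoste \cite{Lacoste-spines} proved that, both for $\Sp_{2g}\BZ$ and for $\Aut(\SL_m\BZ)$ with $m\ge3$, the set of points with three independent shortest vectors contains no equivariant deformation retract. Theorem \ref{main} applies to both groups. For instance:

\begin{cor}
The Siegel upper half-space of degree $g$ retracts $\Sp_{2g}\BZ$-equivariantly onto a cocompact minimal invariant spine of dimension $g^2$.\qed
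\end{cor}

The closest general result is due to Aramayona, Degrijse, Mart\'inez-P\'erez and Souto \cite{ADMS} for classical simple groups, and to Lacoste \cite{Lacoste-dim} for all lattices. It asserts that $S$ is equivariantly homotopy equivalent to an abstract proper $\Gamma$-complex of dimension $\vcdim(\Gamma)$. Theorem \ref{main} realizes such a complex inside $S$ and makes it minimal. We do not use their theorem, and so we obtain a new proof of it.

In $\BQ$-rank at least two the spines of Theorem \ref{main} are not explicit. For general linear groups, however, the classical retracts need no modification:

\begin{thm}\label{wr}
Let $D$ be a finite-dimensional division algebra over $\BQ$ and $\Gamma\subset\GL_mD$ the stabilizer of a lattice in $D^m$. For every choice of weights, Ash's well-rounded retract has properties (3) and (4) of Theorem \ref{main}.
\end{thm}

The theorem of Pettet and Souto is statement (3) for $D=\BQ$, constant weights and $\Gamma'=\SL_m\BZ$.

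\medskip

In both theorems we obtain minimality by showing that every open piece of $\CX$ carries a non-trivial compactly supported cohomology class. This is a version of the strategy of \cite{PS}, attributed there to Bestvina, in which one looks for a non-trivial cycle meeting the retract in one generic point. The main case of Theorem \ref{main} is that of an irreducible lattice of $\BQ$-rank $q\ge2$. The Borel--Serre boundary is then $(q-2)$-connected. If $\Gamma$ is torsion-free, Wall's theorem on trading handles \cite{Wall} directly gives a retract of codimension $q$, though not a minimal one. To allow torsion we trade handles in the complement of the singular set. As in \cite{ADMS,Lacoste-dim}, this calls for control of the compactly supported cohomology of the singular set, which we derive from the work of Berndt and Olmos \cite{BO} on totally geodesic submanifolds. Finally, we slide one orbit of top-dimensional cells over the rest of the retract until no part of it can be spared.

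\medskip

In Section \ref{sec:taut} we give the cohomological criterion for minimality, and in Section \ref{sec:wr} we use it to prove Theorem \ref{wr}. Section \ref{sec:infinity} recalls the structure at infinity of $S/\Gamma$ and deals with rank one. In Section \ref{sec:proof} we deduce Theorem \ref{main} from Proposition \ref{key}, whose proof occupies Sections \ref{sec:fixed}, \ref{sec:handles} and \ref{sec:slide}.

\medskip

\noindent{\bf Notation.} Throughout, $n=\dim S$. We write $H_c^*$ for compactly supported Alexander--Spanier cohomology; for a locally finite complex it is computed by finitely supported cellular cochains. The cochain dual to a cell $\tau$ is $\tau^*$. Coefficients are rational, except in Sections \ref{sec:fixed} and \ref{sec:handles}, where they are integral. Invariant triangulations are taken so fine that the stabilizer of each simplex fixes it pointwise and the quotient is a simplicial complex. Our reference for piecewise linear (PL) topology is \cite{RS}.

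\section{Taut complexes}\label{sec:taut}

\begin{defi}
A locally finite complex $X$ of dimension $d$ is {\em taut} if the map $H^d_c(U)\to H^d_c(X)$ is non-zero for every non-empty open set $U\subset X$.
\end{defi}

\begin{lem}\label{taut}
Let $\Gamma$ be a virtually torsion-free group acting properly, cocompactly and cellularly on a contractible taut complex $X$. Then $\dim X=\vcdim(\Gamma)$, every map $X\to X$ properly homotopic to the identity is surjective, and no proper contractible subset of $X$ is invariant under a finite index subgroup of $\Gamma$.
\end{lem}

\begin{proof}
Let $d=\dim X$. A torsion-free finite index subgroup $\Gamma'$ acts freely on $X$, and $H^d(\Gamma';\BQ\Gamma')=H_c^d(X)\ne0$. Hence $\vcdim(\Gamma)=d$.

Suppose that $f$ is properly homotopic to the identity and that the open set $U=X\setminus f(X)$ is not empty. Take a non-zero class $c\in H_c^d(X)$ coming from $H_c^d(U)$. It restricts to zero on $f(X)$, and thus $c=f^*c=0$, a contradiction.

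Finally, let $Z\subset X$ be contractible and invariant under a finite index subgroup $\Gamma'$, which we may take to be torsion-free. Working skeleton by skeleton, we find a $\Gamma'$-equivariant map $f:X\to Z$ and a $\Gamma'$-equivariant homotopy in $X$ from $f$ to the identity. This homotopy is proper because the action is proper and cocompact. So $f(X)=X$, and $Z=X$.
\end{proof}

We will check tautness in three ways.

\begin{lem}\label{check}
Let $X$ be a locally finite complex of dimension $d$. Each of the following conditions implies that $X$ is taut.
\begin{itemize}
\item[(a)] The open $d$-cells are dense in $X$, and $[\tau^*]\neq0$ in $H^d_c(X)$ for each $d$-cell $\tau$.
\item[(b)] $X$ is a closed subset of $S\cong\BR^n$, and for every open set $O\subset S$ meeting $X$ the map $H_{n-d}(O,O\setminus X)\to H_{n-d}(S,S\setminus X)$ is non-zero.
\item[(c)] $X$ is a finite product of taut complexes.
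\end{itemize}
\end{lem}

\begin{proof}
In case (a), every non-empty open set contains a ball in some $d$-cell $\tau$, and a generator of the top cohomology of this ball maps to $\pm[\tau^*]$. In case (b), Alexander duality identifies the given map with $H_c^d(X\cap O)\to H_c^d(X)$. Case (c) is the K\"unneth formula.
\end{proof}

\section{The well-rounded retract}\label{sec:wr}

We first recall the setting of \cite{Ash84}; see also \cite{AM}. Let $A=D\otimes_\BQ\BR$, let $\Tr:A\to\BR$ be the trace of the regular representation, and fix a positive involution $a\mapsto a^*$ of $A$. We regard $D^m\subset A^m$ as right modules of column vectors. Let $\CH$ be the vector space of quadratic forms $Q(x)=\Tr(x^*Hx)$ on $A^m$, where $H=H^*$ is an $m\times m$ matrix over $A$. In this section $S$ is the space of positive definite forms in $\CH$ up to scaling. It is diffeomorphic to a euclidean space.

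Let $L\subset D^m$ be a lattice and $\Gamma$ its stabilizer. A choice of {\em weights} is a positive $\Gamma$-invariant function $w$ on the set of lines in $D^m$; it takes finitely many values. The {\em minimal vectors} of a positive definite form $Q$ are the $v\in L\setminus\{0\}$ which minimize $w(vD)Q(v)$. There are finitely many of them, and the minimal vectors of any form close to $Q$ are among those of $Q$. The {\em well-rounded retract} $\CX\subset S$ consists of the forms whose minimal vectors span $D^m$. Ash \cite{Ash84} proved that $\CX$ is a cocompact $\Gamma$-equivariant deformation retract of $S$, and a cell complex of codimension $m-1$.

For non-zero $v,v'\in D^m$, write $v\sim v'$ if the matrix $vv^*$ is a positive multiple of $v'v'^*$. In this case $vD=v'D$, and the functionals $Q\mapsto Q(v)$ and $Q\mapsto Q(v')$ on $\CH$ are positively proportional. The next lemma takes the place of \cite[Lemma 3.3]{PS}.

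\begin{lem}\label{face}
Let $M\subset D^m\setminus\{0\}$ be a finite spanning set. There are a basis $v_1,\dots,v_m\in M$ and a form $R\in\CH$ such that $R(v)\ge0$ for all $v\in M$, with equality exactly when $v\sim v_i$ for some $i$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being empty. Choose a hyperplane $U=\ker\varphi\subset D^m$ spanned by elements of $M$. For $v\in M\setminus U$ put
$$\hat v=\frac{v\varphi(v)^*}{\Tr(\varphi(v)\varphi(v)^*)}\in A^m.$$
The matrix $\hat v\varphi(\hat v)^{-1}\hat v^*$ is a positive multiple of $vv^*$, and $\hat v$ is in turn determined by $vv^*$ up to scale. Hence $\hat v=\hat v'$ if and only if $v\sim v'$.

The points $\hat v$ lie in the affine hyperplane $\Tr\circ\varphi=1$. So there is a real linear functional which vanishes at one of them, say $\hat v_m$, and is positive at the others. Write it as $\Tr\circ\psi$ with $\psi:A^m\to A$ linear over $A$. The form $R_1(x)=\Tr(\varphi(x)^*\psi(x))$ belongs to $\CH$ and vanishes on $U$. On $M\setminus U$ it is non-negative, and vanishes exactly at the $v\sim v_m$.

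Apply the induction hypothesis to $M\cap U$, obtaining $v_1,\dots,v_{m-1}$ and a form on $U$. Let $R_2$ be the pull-back of this form under the projection to $U$ along $v_m$. For small $\epsilon>0$, the form $R=R_1+\epsilon R_2$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wr}]
By Lemma \ref{taut} it is enough to verify condition (b) of Lemma \ref{check}. If $m=1$ then $\CX=S$, so assume $m\ge2$. Let $O$ be an open neighborhood of a point $Q\in\CX$, and apply Lemma \ref{face} to the minimal vectors of $Q$. For small $\epsilon>0$, the form $Q_0=Q+\epsilon R$ lies in $O$ and has $v_1,\dots,v_m$ among its minimal vectors. Moreover, each of its minimal vectors $v$ satisfies $v\sim v_i$ for some $i$. The two proportional functionals agree at $Q_0$ once they are weighted, so that $w(vD)Q'(v)=w(v_iD)Q'(v_i)$ for all $Q'\in\CH$.

Let $\varphi_1,\dots,\varphi_m$ be the dual basis and $\Delta$ the standard $(m-1)$-simplex. For small $\delta>0$ the forms
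$$Q_t(x)=Q_0(x)+\delta\sum_it_i\Tr(\varphi_i(x)^*\varphi_i(x)),\qquad t\in\Delta,$$
lie in $O$. If $t\in\D\Delta$, the minimal vectors of $Q_t$ span the same proper subspace as the $v_i$ with $t_i=0$. Thus $t\mapsto Q_t$ defines a class in $H_{m-1}(O,O\setminus\CX)$. We show that its boundary is non-zero in $\tilde H_{m-2}(S\setminus\CX)$.

Let $F_i$ be the span of $v_1,\dots,v_i$. Let $O_i$ be the set of $Q'\in S\setminus\CX$ such that the span of the minimal vectors of $Q'$ does not meet $F_i\setminus F_{i-1}$. The sets $O_i$ are open. A subspace of dimension $k$ meets exactly $k$ of the sets $F_i\setminus F_{i-1}$, and so the $O_i$ cover $S\setminus\CX$ and have empty intersection. A subordinate partition of unity is therefore a map $S\setminus\CX\to\D\Delta$. For $t\in\D\Delta$ we have $Q_t\in O_i$ if and only if $t_i>0$. Hence the composition $\D\Delta\to S\setminus\CX\to\D\Delta$ maps each face into itself and is homotopic to the identity.
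\end{proof}

\section{The structure at infinity}\label{sec:infinity}

We return to a symmetric space $S$ of non-compact type. Lattices in $\Isom(S)$ are virtually torsion-free by Selberg's lemma. In this section $\Gamma$ is irreducible and not cocompact. The basic facts about lattices used below can be found in \cite{Morris}.

If $S$ has rank one, set $q=1$. Otherwise Margulis' arithmeticity theorem provides a connected, $\BQ$-simple, adjoint group $\bG$ with $\bG(\BR)^\circ=\Isom(S)^\circ$ such that $\Gamma$ is commensurable with $\bG(\BZ)$. We then let $q\ge1$ be the $\BQ$-rank of $\bG$. Each irreducible factor of $S$ has rank at least $q$. By Borel's density theorem, $\Gamma\cap\bG$ is Zariski dense in $\bG$, and $\Gamma$ acts faithfully on $\bG$ by automorphisms defined over $\BQ$.

\medskip

When $q=1$, the retract we need is the familiar one (compare \cite{Yasaki} and \cite[Proposition 2.6]{ADMS}), and the only new point is its tautness.

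\begin{prop}\label{rank1}
If $q=1$, then $S$ has a cocompact $\Gamma$-equivariant deformation retract which has an invariant triangulation and is taut.
\end{prop}

\begin{proof}
By reduction theory \cite{Borel,GR} there is an invariant family of pairwise disjoint closed horoballs such that $\Gamma$ acts cocompactly on the complement of their interiors. Write them as $\{b\le0\}$, where $b$ runs over an invariant family of Busemann functions. Since the horoballs are disjoint, a comparison of volumes shows that the sets $\{b\le t\}$ form a locally finite family for every $t$. The function $\beta=\min_bb$ is therefore continuous, and it is bounded above.

Let $\CX$ be the set of points where the minimum is attained at least twice. It is closed, invariant and disjoint from the horoballs, hence cocompact. It is semi-analytic of dimension at most $n-1$. Triangulating $\CX/\Gamma$ compatibly with the orbit types \cite{Hironaka} and lifting, we get an invariant triangulation.

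For $b\ne b'$, the gradients $\nabla b$ and $\nabla b'$ are distinct unit vectors at every point. So $b-b'$ increases strictly along the gradient lines of $b$. Starting at a point of $\{b=\beta\}$, follow the gradient line of $b$. As $\beta$ is bounded above, the line meets $\CX$, and immediately after the first time it does so we have $b>\beta$. It follows that this first time is continuous on $\{b=\beta\}$. Flowing up to it retracts $S$ equivariantly onto $\CX$.

The complement of $\CX$ is the disjoint union of the open sets $S_b$ on which $b$ is the only minimizer. If $b(x)=\beta(x)$, then moving from $x$ in the direction $-\nabla b$ leads immediately into $S_b$. Hence every neighborhood $O$ of a point of $\CX$ meets two of the sets $S_b$. Taking $O$ to be a ball, we see that $H_1(O,O\setminus\CX)\to H_1(S,S\setminus\CX)$ is non-zero. Thus $\dim\CX=n-1$, and Lemma \ref{check}(b) applies.
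\end{proof}

Assume now that $q\ge2$, and set $d=n-q$. An irreducible root system of rank at least two has more positive roots than its rank, and so
\begin{equation}\label{dims}
d>q,\qquad d\ge3,\qquad n\ge5.
\end{equation}

The bordification of Borel and Serre \cite{BS} is natural under automorphisms of $\bG$ defined over $\BQ$. So $\Gamma$ acts on it, properly and cocompactly. Removing an invariant collar of its boundary and rounding corners, we obtain a smooth, invariant, cocompact submanifold $W\subset S$ such that, equivariantly,
\begin{equation}\label{collar}
S=W\cup(\D W\times[0,\infty)).
\end{equation}
We fix an invariant smooth triangulation of $S$ in which $W$ is a subcomplex \cite{Illman}.

By \cite{BS}, the boundary $\D W$ has the homotopy type of the rational Tits building $\mathcal T$ of $\bG$, which is that of a non-trivial wedge of $(q-1)$-spheres. The resulting isomorphism in homology is equivariant. Duality gives, with integral or rational coefficients,
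\begin{equation}\label{steinberg}
H_c^j(W)=0\ \text{ for }j\ne d,\qquad H_c^d(W)\cong\tilde H_{q-1}(\mathcal T)\neq0.
\end{equation}
The last isomorphism is equivariant up to the orientation character. In particular, we can view the elements of $H^d_c(W)$ as finite linear combinations of minimal parabolic $\BQ$-subgroups, which $\Gamma$ permutes up to sign.

\begin{lem}\label{norm}
Let $c\in H_c^d(W)$ be non-zero. Every finite subgroup of $\Gamma$ has a conjugate $\Phi$ in $\Gamma$ with $\sum_{h\in\Phi}hc\ne0$.
\end{lem}

\begin{proof}
Let $1\ne h\in\Gamma$, and let $\bP,\bP'$ be minimal parabolic $\BQ$-subgroups. We claim that the Zariski closed condition
$$h(x\bP x^{-1})=x\bP'x^{-1}$$
does not hold for all $x\in\bG$. If it did, replacing $x$ by $xp$ with $p\in\bP$ would show that $\bP$ normalizes $\bP'$. Then $\bP=\bP'$, and $h$ preserves every conjugate of $\bP$. It follows that $y^{-1}h(y)$ lies in all conjugates of $\bP$, for every $y\in\bG$. Their intersection is trivial because $\bG$ is adjoint and $\BQ$-simple. So $h=1$, and the claim is proved.

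Let $\mathcal P$ be the finite support of $c$. By Zariski density there is $\gamma\in\Gamma\cap\bG$ such that $\gamma^{-1}h\gamma\mathcal P\cap\mathcal P=\emptyset$ for all non-trivial $h$ in the given finite group. For the conjugate by $\gamma$, the term $c$ in the sum cannot be cancelled.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

The last three sections of the paper are devoted to the following statement.

\begin{prop}\label{key}
If $\Gamma$ is irreducible of $\BQ$-rank $q\ge2$, then $S$ has a cocompact $\Gamma$-equivariant deformation retract which has an invariant triangulation and is taut.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
By Lemma \ref{taut}, we only need a cocompact equivariant deformation retract which has an invariant triangulation and is taut. If $\Gamma$ is cocompact, $S$ itself will do. For all other irreducible lattices, use Proposition \ref{rank1} or Proposition \ref{key}.

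In general there is a decomposition $S=S_1\times\dots\times S_k$, unique up to order, such that $\Gamma$ has a finite index subgroup $\Gamma_1\times\dots\times\Gamma_k$ with $\Gamma_i$ an irreducible lattice in $\Isom(S_i)^\circ$. The group $\Gamma$ permutes the factors. The stabilizer of the $i$-th factor acts on $S_i$ through a group $\Lambda_i$ which contains $\Gamma_i$ with finite index, and which is therefore an irreducible lattice.

For one factor in each $\Gamma$-orbit, choose a retract $\CX_i\subset S_i$ for $\Lambda_i$, along with its deformation retraction and triangulation. Use $\Gamma$ to carry these choices to the other factors. Then $\CX=\CX_1\times\dots\times\CX_k$ is a cocompact $\Gamma$-equivariant deformation retract of $S$. The barycentric subdivision of its product cell structure is an invariant triangulation, and $\CX$ is taut by Lemma \ref{check}(c).
\end{proof}

\section{Fixed point sets}\label{sec:fixed}

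From now on $\Gamma$ is irreducible of $\BQ$-rank $q\ge2$. By a {\em fixed set} we mean a non-empty set of the form $S^g$ with $1\ne g\in\Gamma$. The {\em singular set} $\Sigma\subset S$ is the union of the fixed sets. It is a subcomplex, and a locally finite union of totally geodesic submanifolds.

\begin{prop}\label{singular}
We have $\dim\Sigma\le d$ and $H_c^d(\Sigma\cap W)=0$.
\end{prop}

We use three results from \cite{BO}: Theorems 1.1 and 1.2 there, and the lemma on slice representations in Section 5. Statement (ii) goes back to Onishchik.

\begin{bo}
Let $S$ be an irreducible symmetric space of non-compact type and rank $r\ge2$. Let $F\ne S$ be a connected totally geodesic submanifold, and $\ff=T_xF$ the corresponding Lie triple system.
\begin{itemize}
\item[(i)] The codimension of $F$ is at least $r$.
\item[(ii)] If it is $2$, then $S$ is the symmetric space of $\SL_3\BR$ or of $\SO(2,k)$ with $k\ge3$.
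\item[(iii)] If $F$ is not flat, the connected group with Lie algebra $[\ff,\ff]$ acts non-trivially on the normal space of $F$ at $x$.
\end{itemize}
\end{bo}

\begin{lem}\label{codim}
Every fixed set has codimension at least $q$. If equality occurs, then $S$ is irreducible of rank $q$.
\end{lem}

\begin{proof}
If $g$ moves an irreducible factor of $S$ to another one, the codimension of $S^g$ is at least the dimension of that factor, which exceeds $q$. Otherwise $g$ preserves each factor. The sum of the simple ideals of the complex Lie algebra of $\bG$ on which $g$ is trivial is defined over $\BQ$, and hence is zero. So $g$ is non-trivial on each factor. By (i), the codimension of $S^g$ is at least the sum of the ranks of the factors, each of which is at least $q$.
\end{proof}

\begin{lem}\label{escape}
No fixed set $F=S^g$ of dimension $d$ is contained in $W$.
\end{lem}

\begin{proof}
Let $\bH$ be the identity component of the group of fixed points of $g$ in $\bG$. It is a reductive $\BQ$-group, and $H=\bH(\BR)^\circ$ is transitive on $F$. The orbits of a non-trivial $\BQ$-split torus are unbounded in $S/\Gamma$. So it suffices to derive a contradiction from the assumption that $\bH$ contains no such torus.

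Let $\bP$ be a minimal parabolic $\BQ$-subgroup of $\bG$. By Lemma \ref{codim} the real rank of $\bG$ is $q$, and so $\bP$ is also minimal over $\BR$. Hence $\bG(\BR)/\bP(\BR)$ has dimension $d$, and the anisotropic part of the Levi quotient of $\bP$ has a compact group of real points. By our assumption, $(\bH\cap\bP)^\circ$ has no non-trivial unipotent $\BQ$-subgroup and no non-trivial $\BQ$-character. It therefore embeds in that anisotropic part. Thus $B=(H\cap\bP(\BR))^\circ$ is compact and fixes a point $x\in F$. If $H_x$ is the stabilizer of $x$, then
$$\dim H-\dim B\le d=\dim H-\dim H_x,$$
and so $B=H_x^\circ$. Let $\ff=T_xF$, and let $K'\subset H^\circ_x$ be the connected group with Lie algebra $[\ff,\ff]$. It fixes $x$ and a Weyl chamber at infinity, and hence fixes pointwise a maximal flat through $x$. Note that $F$ is not flat, since $d>q$; that is, $K'$ is non-trivial.

Suppose that $K'$ fixes no non-zero vector in $\ff$. Then its fixed space in $T_xS$, which has dimension at least $q$, is the whole normal space of $F$. This contradicts (iii).

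So $K'$ fixes some $0\ne v\in\ff$. Then $[[v,u],v]=0$ for all $u\in\ff$, which implies $[v,\ff]=0$. Choose a maximal abelian subspace $\mathfrak a\subset T_xS$ containing $v$, and let $m_\alpha$ be the multiplicities of the restricted roots. The centralizer of $v$ in $T_xS$ contains $\ff$, and computing its codimension gives
$$\sum_{\alpha>0,\ \alpha(v)\ne0}m_\alpha\le q.$$
The root system is irreducible, so the Weyl orbit of each root spans $\mathfrak a^*$. In particular, every root is conjugate to one with $\alpha(v)\neq0$. The span of the roots with $\alpha(v)\ne0$ is invariant under each reflection, and is therefore all of $\mathfrak a^*$. So the sum has at least $q$ terms, and all multiplicities are equal to one. But then a connected group fixing a maximal flat pointwise acts trivially on each root space, and hence is trivial. Applied to $K'$, this is the desired contradiction.
\end{proof}

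A {\em wall} is a $(d-1)$-dimensional intersection of two distinct $d$-dimensional fixed sets.

\begin{lem}\label{walls}
Walls can exist only if $\bG=\PGL_3$. In that case each $d$-dimensional fixed set has the form $\BR\times\BH^2$, every wall in it is a union of lines $\BR\times\{y\}$, and none of these lines is contained in $W$.
\end{lem}

\begin{proof}
Let $S^{g_1}\cap S^{g_2}$ be a wall and $x$ a point on it. The finite group $\Phi=\langle g_1,g_2\rangle$ acts faithfully on the normal space $V\cong\BR^{q+1}$ of the wall at $x$. By Lemma \ref{codim}, a non-trivial element of $\Phi$ fixes at most a line in $V$, its axis. The elements $g_1$ and $g_2$ have distinct axes.

We claim that $\Phi$ contains two involutions with distinct axes. If $q$ is odd, then $g_i$ has the eigenvalue $-1$ on the orthogonal complement of its axis. So $g_i^2$ fixes a plane and is trivial. If $q$ is even, then both $g_i$ have determinant one. Thus $\Phi\subset\SO(V)$, and each non-trivial element fixes exactly two points, or poles, of the unit sphere. We can now count as in the classification of the finite subgroups of $\SO_3$. If $n_j$ are the orders of the stabilizers for the different orbits of poles, then
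$$\sum_j\Big(1-\frac1{n_j}\Big)=2-\frac2{|\Phi|}.$$
Since there is more than one axis, $(n_j)$ is one of $(2,2,l)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$. In each case at least four poles have stabilizers of order two, and the claim follows.

The product of the two involutions is non-trivial and fixes a subspace of dimension $q-1$ in $V$. Hence $q=2$, and (ii) applies. The symmetric space of $\SO(2,k)$ is Hermitian, and each of its isometries is holomorphic or antiholomorphic. The fixed set of an antiholomorphic isometry has dimension at most $k<2k-2=d$. So the $S^{g_i}$ would be complex submanifolds, and could not meet in the odd dimension $d-1$. We conclude that $\bG$ is a form of $\PGL_3$ of $\BQ$-rank two, that is, $\bG=\PGL_3$.

Here $d=3$. Identify $T_xS$ with the space of traceless symmetric matrices. An isometry fixing $x$ acts by $X\mapsto\pm kXk^{-1}$, where $k\in\SO_3$ is a rotation by some angle $\theta$. Its eigenvalues are $\pm(1,e^{i\theta},e^{-i\theta},e^{2i\theta},e^{-2i\theta})$. The fixed space is three-dimensional only for the sign $+$ and $\theta=\pi$, and then the fixed set is $\BR\times\BH^2$. Two such fixed spaces meet in a plane only if the axes of the two half-turns are orthogonal, and this plane is then tangent to a maximal flat. So each wall is the product of $\BR$ with a geodesic in $\BH^2$.

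Finally, an element of $\Gamma$ with a three-dimensional fixed set is represented by a rational matrix with eigenvalues $\lambda,\lambda,-\lambda$. Its trace $\lambda$ is rational, and so are its eigenspaces. The center of its centralizer is therefore a $\BQ$-split torus. The orbits of this torus are the lines $\BR\times\{y\}$, which are thus unbounded in $S/\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{singular}]
The bound on the dimension is Lemma \ref{codim}. Let $\tau$ be a $d$-simplex of $\Sigma\cap W$ and $F$ the fixed set containing it. By Lemmas \ref{escape} and \ref{walls}, there is a path in $F$ which starts in the interior of $\tau$, misses all walls and leaves $W$. Perturb it so that it also misses the $(d-2)$-skeleton. We get a sequence $\tau=\tau_0,\dots,\tau_k$ of $d$-simplices in $F\cap W$ such that $\tau_{i-1}$ and $\tau_i$ share a codimension one face, and $\tau_k$ has such a face in $\D W$. None of these faces lies in any further $d$-simplex of $\Sigma\cap W$. Taking the coboundaries of their duals gives $[\tau_0^*]=\pm[\tau_1^*]=\dots=\pm[\tau_k^*]=0$.
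\end{proof}

\section{Trading handles}\label{sec:handles}

Call a proper $\Gamma$-complex a {\em model} if the fixed point set of every finite subgroup, including the trivial one, is contractible. The space $S$ is a model, and so is $W$ by \eqref{collar}. By the equivariant Whitehead theorem, any equivariant map between models is an equivariant homotopy equivalence. In particular, an invariant subcomplex of $S$ which is a model is an equivariant deformation retract of $S$. In this section we prove:

\begin{prop}\label{spine}
There is an invariant subpolyhedron $Y\subset W$ of dimension at most $d$ which is a model.
\end{prop}

The tool is the following theorem \cite[Theorem 3]{Wall}; see \cite[Chapter 6]{RS} for handle trading in the PL category.

\begin{wall}
Let $M$ be a compact connected PL manifold of dimension $n$, and $\D_-M$ a compact codimension zero submanifold of $\D M$. If $(M,\D_-M)$ is $r$-connected and $r\le n-4$, then $M$ is obtained from a collar on $\D_-M$ by attaching handles of index greater than $r$.
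\end{wall}

For $Z\subset S$ write $Z_0=Z\setminus\Sigma$. Lefschetz duality gives $H_i(W_0,\D W_0)\cong H_c^{n-i}(W,\Sigma\cap W)$. For $j>d$, the outer terms of the exact sequence
$$H_c^{j-1}(\Sigma\cap W)\to H_c^j(W,\Sigma\cap W)\to H_c^j(W)$$
vanish by Proposition \ref{singular} and \eqref{steinberg}. Hence
\begin{equation}\label{vanish}
H_i(W_0,\D W_0)=0\qquad\text{for }i\le q-1.
\end{equation}
When $\Sigma$ has codimension two, this does not imply that the pair is $1$-connected. We correct this by removing a two-dimensional complex from $W$, in the manner of Quillen's plus construction.

\begin{lem}\label{connected}
There is an invariant PL submanifold $W'\subset W$ of dimension $n$ which is a model, and for which $W_0'$ is connected and $(W'_0,\D W'_0)$ is $(q-1)$-connected.
\end{lem}

\begin{proof}
The singular set has codimension at least $q$ in $W$ and, by \eqref{collar}, also in $\D W$. If $q\ge3$, then $W_0$ and $\D W_0$ are simply connected by general position. By \eqref{vanish} and the Hurewicz theorem we can take $W'=W$.

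Suppose that $q=2$. Then $W_0$ and $\D W_0$ are connected. The group $\pi_1(W_0/\Gamma)$ is finitely generated. So we can choose finitely many disjoint, properly embedded arcs in $W_0/\Gamma$ whose union with $\D W_0/\Gamma$ carries this group. Let $L_1\subset W_0$ be the preimage of this union. The pair $(W_0,L_1)$ is $1$-connected, and $H_1(L_1,\D W_0)$ is the free $\BZ\Gamma$-module generated by lifts $a_1,\dots,a_k$ of the arcs. Both maps in
$$\pi_2(W_0,L_1)\to H_2(W_0,L_1)\to H_1(L_1,\D W_0)$$
are surjective, the first by the relative Hurewicz theorem and the second by \eqref{vanish}. Choose a singular disk mapping to each $a_i$. Since $n\ge5$, general position in $W_0/\Gamma$ allows us to assume that these disks are PL, and that the interiors of all their translates are embedded, pairwise disjoint and disjoint from $L_1$.

Let $L$ be the union of $\D W$, $L_1$ and these translates. The cellular chain complex of $(L,\D W)$ is an isomorphism $\BZ\Gamma^k\to\BZ\Gamma^k$, and so $H_c^*(L,\D W)=0$. Therefore
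$$H_i(W\setminus L)\cong H_c^{n-i}(W,L)\cong H_c^{n-i}(W,\D W)\cong H_i(W).$$
Moreover, $W\setminus L$ is simply connected because $L\setminus\D W$ has codimension at least three. Hence it is contractible. A non-trivial finite subgroup has the same fixed points in $W\setminus L$ as in the interior of $W$, so its fixed point set is contractible too.

Let $C$ be an invariant second derived neighborhood of $L$ in $W$, and let $W'$ be the closure of its complement. Equivariantly, $C\setminus L\cong\D W'\times[0,1)$. It follows that $W'$ is a model, and that $(W'_0,\D W'_0)$ is homotopy equivalent to $(W_0\setminus L,C_0\setminus L)$. The manifolds $C_0$ and $W_0$ are connected, and $\pi_1(C_0)\to\pi_1(W_0)$ is onto because $L_1\subset C_0$. Deleting $L$ removes only boundary points and a set of codimension at least three, and so it changes neither fact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spine}]
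Let $N$ be an invariant second derived neighborhood of $\Sigma\cap W'$ in $W'$, and let $E$ be the closure of $W'\setminus N$. The group $\Gamma$ acts freely on $E$. The boundary of the compact manifold $M=E/\Gamma$ is the union of $\D_-M=(E\cap\D W')/\Gamma$ and $\D_+M=(E\cap N)/\Gamma$. By Lemma \ref{connected}, $(M,\D_-M)$ is $(q-1)$-connected, and $q-1\le n-4$ by \eqref{dims}. Apply Wall's theorem and turn the handle decomposition upside down. We find that $W'$ is obtained from $N$ by adding a collar on $E\cap N$ and finitely many free orbits of handles of index at most $d$.

It remains to collapse. We use the following standard observation (see \cite[Chapter 7]{Zeeman}). If a polyhedron $P$ collapses to $P'$ and $Z\subset P$ is a subpolyhedron of dimension less than $d$, then $P$ collapses to $P'\cup Z'$ for some $Z'\supset Z$ of dimension at most $d$. Indeed, in each elementary collapse of a ball $B\times[0,1]$ to $B\times\{0\}$ one keeps the vertical segments below $Z$. These meet $B\times\{0\}$ in a set of dimension less than $d$, which is added to $Z$ for the next step.

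Collapse each handle to its core, always keeping the attaching spheres of the later handles, and then collapse the collar. This shows that $E$ collapses equivariantly to the union of $E\cap N$ and a polyhedron of dimension at most $d$, which meets $N$ in dimension less than $d$. Next, $N$ collapses to $\Sigma\cap W'$. Explicitly, for the simplices $\Delta$ which meet $\Sigma$ without being contained in it, taken in order of decreasing dimension, the ball $\Delta\cap N$ collapses to $\D\Delta\cap N$. This can be done equivariantly, together with the observation above, because the stabilizer of $\Delta$ fixes $\Delta$ pointwise. In the end $W'$ collapses equivariantly to the union $Y$ of $\Sigma\cap W'$ and a polyhedron of dimension at most $d$. By Proposition \ref{singular}, $\dim Y\le d$.
\end{proof}

\section{Sliding cells}\label{sec:slide}

We now make the retract $Y$ of Proposition \ref{spine} taut. Subdivide the invariant triangulation of $S$ to a triangulation $T$ in which $Y$ is a full subcomplex, and orient the simplices invariantly. Call a $d$-simplex $\tau$ of $Y$ {\em essential} if $[\tau^*]\ne0$ in $H_c^d(Y)$.

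\begin{lem}\label{free}
Some essential simplex $\sigma$ has trivial stabilizer.
\end{lem}

\begin{proof}
The inclusion $Y\subset W$ is an equivariant homotopy equivalence of cocompact complexes. It is therefore a proper homotopy equivalence, and restricts to one between the singular sets. By \eqref{steinberg} and Proposition \ref{singular} we have $H_c^d(Y)\ne0$ and $H_c^d(Y\cap\Sigma)=0$. So $H_c^d(Y)$ is spanned by the duals of the $d$-simplices not contained in $\Sigma$.
\end{proof}

By Lemma \ref{norm}, we can choose representatives $\tau_1,\dots,\tau_k$ of the orbits of inessential $d$-simplices whose stabilizers $\Phi_1,\dots,\Phi_k$ satisfy
\begin{equation}\label{choice}
\sum_{h\in\Phi_i}h[\sigma^*]\ne0\qquad\text{in }H_c^d(Y).
\end{equation}
We will slide $\sigma$ over the $\tau_i$ to make them essential, and then spread its boundary over the whole $(d-1)$-skeleton $K$ of $Y$.

\begin{proof}[Proof of Proposition \ref{key}]
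Let $T'$ be the barycentric subdivision of $T$. Let $f:S\to[0,1]$ be the function which is affine on the simplices of $T'$, equal to $0$ at the vertices in $K$, and equal to $1$ at all other vertices. Then $V=\{f\le\frac12\}$ is an invariant regular neighborhood of $K$. Each point of $\D V$ is the midpoint of a unique segment joining $K$ to $f^{-1}(1)$ within a simplex of $T'$. These segments define an equivariant PL map $p:\D V\to K$ and identify $V$ with its mapping cylinder.

The manifold $V$ is connected, and $K\cup\Sigma$ has codimension at least two. Hence $V\setminus(K\cup\Sigma)$ is connected, and so is $\D V_0=\D V\setminus\Sigma$.

Suppose that we are given a cocompact invariant family of disjoint PL $d$-disks, properly embedded in $\{f\ge\frac12\}$. The union of $K$, the disks, and the segments from their boundaries to $K$ is a closed subset of $S$. It is the cell complex obtained by attaching the disks to $K$ by means of $p$, and we call it the {\em complex of the family}. For example, $Y$ is the complex of the family of disks $D_\tau=\tau\cap\{f\ge\frac12\}$, where $\tau$ runs over the $d$-simplices of $Y$. We modify this family twice.

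\medskip

\noindent{\em First modification.} For each $i$ choose an $n$-simplex of $T$ containing $\tau_i$. Let $D_i^+$ be the intersection of $\{f\ge\frac12\}$ with the cone over $\D\tau_i$ from the barycenter of that $n$-simplex. This disk lies in the interior of the $n$-simplex, and $p$ maps its boundary homeomorphically onto $\D\tau_i$. As $Y$ is full, each $n$-simplex contains at most one $d$-simplex of $Y$. Therefore the translates of the $D_i^+$ are disjoint from each other, from $Y$ and from $\Sigma$.

The boundaries of all our disks have codimension $q\ge2$ in $\D V$. So we can join $\D D_\sigma$ to each $\D D_i^+$ by an arc in $\D V_0$ whose interior misses all these boundaries. Since $\dim\D V\ge4$, we may assume that the arcs project to disjoint embedded arcs in $\D V_0/\Gamma$. Thicken them to thin $d$-dimensional bands in $\D V_0$. Form the union of $D_\sigma$, the bands and the $D_i^+$, and push its interior off $\D V$. The result is a disk $D$, the boundary connected sum of $D_\sigma$ and the $D_i^+$. Replace the orbit of $D_\sigma$ by the orbit of $D$. Let $X_1$ be the complex of the new family and $e$ the cell corresponding to $D$.

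Each sphere $\D\tau_i$ is null-homotopic in the complex obtained from $Y$ by deleting the orbit of the open cell $\sigma$. So in that complex the attaching maps of $e$ and of $\sigma$ are homotopic. Both orbits of cells are free, and hence $X_1$ is equivariantly homotopy equivalent to $Y$.

There are signs $\epsilon_i$ with $\D e=\D\sigma+\sum_i\epsilon_i\D\tau_i$. Consider the equivariant isomorphism of cellular chain complexes $\phi:C_*(X_1)\to C_*(Y)$ which sends $e$ to $\sigma+\sum_i\epsilon_i\tau_i$ and is the identity on the cells outside the orbit of $e$. The matrices of $\phi$ and $\phi^{-1}$ have finitely many non-zero entries in each row and column. Thus $\phi$ induces an isomorphism $\phi^*:H_c^d(Y)\to H_c^d(X_1)$. We have
$$\phi^*\sigma^*=e^*,\qquad\phi^*\tau_i^*=\tau_i^*+\epsilon_i\sum_{h\in\Phi_i}he^*,$$
and $\phi^*\tau^*=\tau^*$ for the essential $\tau$ outside the orbit of $\sigma$. Since $[\tau_i^*]=0$ in $H^d_c(Y)$, the class of $\tau_i^*$ in $H_c^d(X_1)$ is
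$$-\epsilon_i\,\phi^*\Big(\sum_{h\in\Phi_i}h[\sigma^*]\Big),$$
which is non-zero by \eqref{choice}. Hence the dual of every $d$-cell of $X_1$ is non-zero in $H_c^d(X_1)$.

\medskip

\noindent{\em Second modification.} Let $\kappa$ run over representatives of the finitely many orbits of maximal simplices of $K$ in the triangulation $T'$. For each $\kappa$ choose an $n$-simplex $\kappa*\rho$ of $T'$ containing it. Since $K$ is full in $T'$, we have $\rho\subset f^{-1}(1)$. So $\D V\cap(\kappa*\rho)$ is affinely isomorphic to $\kappa\times\rho$, and $p$ is the projection to the first factor.

Choose a small cube $\beta$ in the interior of $\rho$ with $\dim\beta=\dim\rho$, and let $B_\kappa=\kappa\times\beta$. One of the vertices of $\rho$ is the barycenter of an $n$-simplex of $T$, and $B_\kappa$ lies in the interior of this $n$-simplex. For small and generic cubes, the $B_\kappa$ therefore project to disjoint embedded $(n-1)$-balls in $\D V_0/\Gamma$. Since $\dim\kappa\le d-1$, we can choose a central slice $\beta'$ of $\beta$ such that $B_\kappa'=\kappa\times\beta'$ has dimension $d-1$. Then $(B_\kappa,B'_\kappa)$ is a standard ball pair and $p(B'_\kappa)=\kappa$.

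For each $\kappa$, choose also a small $(n-1)$-ball around a generic point of $\D D$ which meets $\D D$ in a standard ball pair. We take these balls to have disjoint embedded images in $\D V_0/\Gamma$. This manifold is connected. By the disk theorem \cite[Chapter 3]{RS}, it has a compactly supported PL isotopy carrying the small pairs to the images of the pairs $(B_\kappa,B'_\kappa)$. There is no obstruction from orientations, since a standard pair admits a reflection in a normal direction. Extend the isotopy over a collar in $\{f\ge\frac12\}_0/\Gamma$, and lift it to an equivariant isotopy of $\{f\ge\frac12\}$ which is the identity near $\Sigma$. Apply it to all the disks of the family defining $X_1$, and let $\CX$ be the complex of the resulting family.

\medskip

The attaching maps of $\CX$ differ from those of $X_1$ by an equivariant homotopy in $K$. So $\CX$ is a cocompact model with the same cellular chain complex as $X_1$. In particular, the dual of each of its $d$-cells is non-zero in $H_c^d(\CX)$. Moreover, the boundaries of the translates of the new disk $D$ contain all the $B'_\kappa$, and hence $p$ maps their union onto $K$. Thus the open $d$-cells are dense in $\CX$, and $\CX$ is taut by Lemma \ref{check}(a).

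Finally, $\CX$ meets each simplex of $T'$ in a semi-algebraic set. Triangulate $S/\Gamma$ compatibly with $\CX/\Gamma$ and with the images of the simplices of $T'$ \cite{Hironaka}. The lift is an invariant triangulation of $S$ in which $\CX$ is a subcomplex. Being a model, $\CX$ is an equivariant deformation retract of $S$. This proves Proposition \ref{key}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
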